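\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\def\II{{\mathbb I}}
\def\ZZ{{\mathbb Z}}
\def\RR{{\mathbb R}}
\def\EE{{\mathbb E}}
\def\PP{{\mathbb P}}
\def\Ee{{\mathcal E}}
\def\sgn{\operatorname{sgn}}
\def\tr{\operatorname{tr}}
\def\vol{\operatorname{vol}}
\def\dimp{\dim_{\operatorname{p}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\title{\sffamily Pseudo-dimension and entropy in optimal recovery of convex classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $W$ be a bounded convex set in $L_q$. Denote by $\rho_n(W)_q$ the least error with which $W$ can be approximated by a set of pseudo-dimension $n$, and by $\varepsilon_n(W)_q$ the least error for sets of $2^n$ functions. These widths are also the errors of optimal adaptive sampling recovery by such sets, and they are known to have the same order on Besov classes. We compare them for arbitrary convex classes. If $1\le q<\infty$ and $\alpha>1-1/q$, then
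\[
\rho_n(W)_q\asymp n^{-\alpha}\quad\Longleftrightarrow\quad\varepsilon_n(W)_q\asymp n^{-\alpha}.
\]
If $\alpha>1$ and $\varepsilon_n(W)_\infty\asymp n^{-\alpha}$, then
\[
(n\log n)^{-\alpha}\ \ll\ \rho_n(W)_\infty\ \ll\ n^{-\alpha},
\]
and both ends are attained. The restrictions on $\alpha$ are sharp. The main step shows that uniform approximation of the linear functions on the $N$-dimensional Euclidean ball, with any fixed error less than $1$, requires pseudo-dimension of exact order $N/\log N$. The same order is obtained for the least VC-dimension of a disambiguation of half-spaces with a fixed margin. This answers a question of Alon, Hanneke, Holzman and Moran.
\end{abstract}

\section{Introduction}

The aim of this paper is to find how well the functions of a convex class can be recovered when the recovering functions come from a set of limited capacity. Let $\Omega$ be a set, for instance the cube $\II^d:=[0,1]^d$. By $L_\infty$ we mean the space of bounded real functions on $\Omega$ with the sup-norm $\|\cdot\|_\infty$. For $1\le q<\infty$ we assume that $\Omega$ carries a measure, and $L_q$ is the Lebesgue space with the norm $\|\cdot\|_q$. Approximating functions are always defined at every point. We write $A_n\ll B_n$ if $A_n\le CB_n$ with $C$ independent of $n$, and $A_n\asymp B_n$ if this holds in both directions.

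We begin with the two usual measures of capacity. A set $G$ of functions {\em shatters} the points $x_1,\dots,x_n$ at the levels $t_1,\dots,t_n\in\RR$ if the {\em patterns} $({\bf 1}[g(x_i)>t_i])_{i=1}^n$, $g\in G$, take all $2^n$ values. The {\em pseudo-dimension} $\dimp G$ is the supremum of such $n$. For $\{\pm1\}$-valued functions it is the VC-dimension. For $W\subset L_q$ put $E(W,G)_q:=\sup_{f\in W}\inf_{g\in G}\|f-g\|_q$ and
\[
\varepsilon_n(W)_q:=\inf_{|G|\le2^n}E(W,G)_q,\qquad
\rho_n(W)_q:=\inf_{\dimp G\le n}E(W,G)_q .
\]
These are the entropy number and the non-linear width of Ratsaby and Maiorov (see \cite{MR}). Since $\dimp G\le\log_2|G|$, we always have $\rho_n\le\varepsilon_n$.

Dinh D\~ung \cite{D2,D3} introduced the corresponding quantities of adaptive sampling recovery. An algorithm selects $n$ points depending on $f$, and from these points and the values of $f$ at them it produces an element of $G$. The least worst-case error is denoted by $e_n(W)_q$ under the restriction $|G|\le2^n$, and by $r_n(W)_q$ under the restriction $\dimp G\le n$. In this model the selection of points is unrestricted, and for $W\subset C(\II^d)$ it can be made injective. Hence
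\begin{equation}\label{sampling}
e_n(W)_q=\varepsilon_n(W)_q,\qquad r_n(W)_q=\rho_n(W)_q,\qquad n\ge1 .
\end{equation}
Lower bounds for these quantities also apply to every more restrictive kind of adaptivity. For the unit ball of the Besov space $B^\alpha_{p,\theta}$ with $\alpha>d/p$, it is proved in \cite{D2,D3} that
\begin{equation}\label{Besov}
r_n(SB^\alpha_{p,\theta})_q\ \asymp\ e_n(SB^\alpha_{p,\theta})_q\ \asymp\ n^{-\alpha/d},\qquad 0<q\le\infty .
\end{equation}
Thus on these classes an infinite set of pseudo-dimension $n$ does no better, in order, than $2^n$ functions. We ask whether this is a general law.

Let us recall what is known. Sharp lower bounds of $\rho_n$ have been obtained class by class, from explicit families of test functions \cite{MR,D1,D2,Si}. For general uniformly bounded classes and $q<\infty$, there is a lower bound in terms of entropy which loses a power of $\log n$ \cite{AFGM}. For $q=\infty$ the general tool is to find points which $W$ itself shatters with a margin. This detects the entropy of $W$ in the spaces $L_2(\mu)$ \cite{RV}, rather than in the sup-norm, and it can miss the true order by a power of $n$.

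Our first main result is as follows.

\begin{theorem}\label{ThMain}
Let $1\le q\le\infty$, $\alpha>1-1/q$, $\beta\in\RR$, and $\varphi(n):=n^{-\alpha}(\log(n+2))^\beta$. Let $W$ be a bounded convex subset of $L_q$.
\begin{itemize}
\item[(i)] If $q<\infty$, then $\rho_n(W)_q\ll\varphi(n)$ if and only if $\varepsilon_n(W)_q\ll\varphi(n)$. The same is true with $\asymp$ in place of $\ll$.
\item[(ii)] If $\rho_n(W)_\infty\ll\varphi(n)$, then $\varepsilon_n(W)_\infty\ll\varphi(n)(\log n)^\alpha$. If $\varepsilon_n(W)_\infty\asymp\varphi(n)$, then
\[
\varphi(n)(\log n)^{-\alpha}\ \ll\ \rho_n(W)_\infty\ \ll\ \varphi(n).
\]
\item[(iii)] These assertions are sharp. For each $\alpha>1$ there is a compact convex symmetric set $W\subset C(\II^d)$ with
\[
\varepsilon_n(W)_\infty\asymp n^{-\alpha},\qquad\rho_n(W)_\infty\asymp(n\log n)^{-\alpha}.
\]
For each $q$ there are compact convex sets with $\rho_n(W)_q\le(n+1)^{-(1-1/q)}$ whose entropy numbers tend to zero arbitrarily slowly.
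\end{itemize}
\end{theorem}

By \eqref{sampling}, the theorem holds for $r_n$ and $e_n$ as well. So for $q<\infty$ the first relation in \eqref{Besov} is, above the critical order, a consequence of convexity alone. For $q=\infty$ the two quantities still have the same power order, but the relation itself can fail.

The difficulty of the uniform norm is already present in one finite-dimensional example. Let $B^N$ be the unit ball of $\RR^N$ with the Euclidean norm $|\cdot|$. Denote by $\kappa(N,\delta)$ the least pseudo-dimension of a set of functions on $B^N$ which contains, for every $y\in B^N$, a function $g_y$ with
\[
|g_y(x)-\ip yx|\le\delta,\qquad x\in B^N .
\]
Shattering with a margin gives only a lower bound of order $\min(N,\delta^{-2})$. The same problem arises in learning theory. A set of $\{\pm1\}$-valued functions on the unit sphere of $\RR^N$ is a {\em disambiguation of the half-spaces with margin $\gamma$} if for every unit vector $y$ it contains a function equal to $\sgn\ip yx$ whenever $|\ip yx|\ge\gamma$. Alon, Hanneke, Holzman and Moran \cite{AHHM} asked whether there are disambiguations with VC-dimension bounded independently of $N$; see also \cite{CMW}. The answer was known to be negative with the VC-dimension replaced by the sign-rank \cite{HHM} or by the Littlestone dimension \cite{BHHLT}, both of which are larger. We know of no earlier lower bound for the VC-dimension that grows with $N$.

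\begin{theorem}\label{ThBall}
Let $0<\delta_0<1$. For all $N\ge1$ and $0<\delta\le\delta_0$,
\[
\kappa(N,\delta)\ \asymp\ N\,\frac{\log(2/\delta)}{\log(2N/\delta)},
\]
with constants depending only on $\delta_0$. For every fixed $0<\gamma<1$, the least VC-dimension of a disambiguation of the half-spaces with margin $\gamma$ in $\RR^N$, $N\ge2$, has the order $N/\log N$.
\end{theorem}

For the lower bound in Theorem \ref{ThBall}, we maximize the mean approximation error over product measures, with a penalty for loss of entropy. The second-order condition at the maximum forces the approximants to follow the small fluctuations of the linear functions. This argument was suggested by Eldan's stochastic localization \cite{El}. Singular values of large sets are also used in work on the gap Hamming problem \cite{Sh}. For the upper bound, we hide these fluctuations under a random noise of small pseudo-dimension. To pass from balls to arbitrary convex sets, we adapt the $\ell$-position and Pisier's interpolation argument for regular $M$-ellipsoids \cite[Chapters 3 and 7]{P2}. For $q<\infty$ we show that a convex class contains many separated functions with an approximate common majorant, and then truncate, as in \cite{MR}.

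Section \ref{Prelim} collects the known facts that we use. The upper bound of Theorem \ref{ThBall} is proved in Section \ref{Upper}. Sections \ref{LowerInf} and \ref{LowerQ} contain the lower bounds for $q=\infty$ and $q<\infty$. In Section \ref{Orders} we complete the proofs of both theorems and give some applications.

\section{Preliminary background}\label{Prelim}

The letters $C,c$ denote positive constants which may change from line to line, and $\log$ is the natural logarithm. For real $s\ge0$ we put $\varepsilon_s:=\varepsilon_{\lfloor s\rfloor}$ and $\rho_s:=\rho_{\lfloor s\rfloor}$. For $0\le a\le b$ we use the weight
\[
\psi(t)=\psi_{a,b}(t):=\max(t^{-a},t^{-b}),\qquad t>0 .
\]
It is non-increasing, and $\psi(tt')\le\psi(t)\psi(t')$.

A set of pseudo-dimension $0$ consists of one function, so $\rho_0=\varepsilon_0$. A linear space of dimension $N$ has pseudo-dimension $N$. The pseudo-dimension does not increase under composition with a mapping of domains. Nor does it increase under a substitution $g(x)\mapsto\Theta(x,g(x))$ with $\Theta$ non-decreasing in the second variable. This covers truncation, addition of a fixed function, and multiplication by a fixed non-negative function. If functions are glued from sets $G_j$ given on disjoint domains, the resulting set has pseudo-dimension at most $\sum_j\dimp G_j$.

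\begin{lemma}[Haussler \cite{Ha}]\label{Haussler}
Let $\mu$ be a probability measure, and let $G$ be a set of measurable functions with $|g|\le R$ and $\dimp G\le n$. For $0<\eta\le1$, a subset of $G$ with mutual distances at least $2R\eta$ in $L_1(\mu)$ has at most $(30/\eta)^n$ elements. Consequently, for $0<\eta\le R$, the set $G$ splits into at most $(22R/\eta)^{2n}$ classes of diameter at most $\eta$ in $L_2(\mu)$.
\end{lemma}

The second assertion follows from the first and the inequality $\|g-g'\|_2^2\le2R\|g-g'\|_1$. The next lemma is Sudakov's inequality \cite[Chapter 5]{P2}, applied to a set of Gaussian width at most $R\sqrt n$.

\begin{lemma}\label{Sudakov}
If $|v_i|\le1$ for $i=1,\dots,n$, then the set $\{(\ip\xi{v_i})_{i=1}^n:|\xi|\le R\}$ is covered by at most $\exp(CR^2/\eta^2)$ Euclidean balls of radius $\eta\sqrt n$.
\end{lemma}

A {\em kernel} is a real function $H(y,z)$ on a product $Y\times Z$. Its {\em rank} is the dimension of the span of its rows $H(y,\cdot)$. We call $H$ {\em $(J,\eta)$-simple} if, for every finitely supported probability measure $\mu$ on $Z$, the set $Y$ splits into at most $J$ classes such that rows in one class differ by at most $\eta$ in $L_2(\mu)$. A bound for the rank and this property are both preserved by arbitrary substitutions $y=y(y')$, $z=z(z')$.

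By a {\em body} we mean an origin-symmetric convex body in a finite-dimensional space $V$. Its norm is $\|\cdot\|_K$ and its polar is $K^\circ\subset V^*$. For bodies $K,L$, let $\varepsilon_s(K,L)$ be the entropy number of $K$ in the norm $\|\cdot\|_L$, and let
\[
c_s(K,L):=\min\{t:\ K\cap F\subset tL\ \text{for a subspace $F$ of codimension at most $s$}\}.
\]
Both sequences are submultiplicative; for instance, $c_{s+s'}(K,L)\le c_s(K,Q)c_{s'}(Q,L)$. By duality, $c_s(K,L)\le t$ means that $L^\circ\subset F'+tK^\circ$ with $\dim F'\le s$. Carl's inequality \cite{Ca} for Gelfand and Kolmogorov numbers gives, for $m\ge1$ and $\Gamma>0$,
\begin{equation}\label{Carl}
\max\{\varepsilon_{m/2}(K,L),\ \varepsilon_{m/2}(L^\circ,K^\circ)\}\ \le\ C_\Gamma\,\sup_{s>0}\frac{c_s(K,L)}{\psi_{0,\Gamma}(s/m)} .
\end{equation}

For a linear map $u:\RR^l\to V$ and a body $Q$, put $\ell_Q(u):=(\EE\|u\xi\|_Q^2)^{1/2}$, where $\xi$ is a standard Gaussian vector. By the theorem of Pajor and Tomczak-Jaegermann \cite{PT}, for every $s>0$ there is a subspace $F\subset V$ with $\dim F\le s$ such that
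\begin{equation}\label{PTJ}
u(B^l)\subset F+Cs^{-1/2}\ell_Q(u)\,Q .
\end{equation}
Equivalently, $|u^*\phi|\le Cs^{-1/2}\ell_Q(u)\|\phi\|_{Q^\circ}$ for $\phi\in F^\perp$.

\begin{lemma}\label{Interp}
Let $0<\theta<1$, let $K$ be a body and $\Ee$ an ellipsoid. There is a body $Q$ such that, with $C$ depending only on $\theta$,
\begin{gather}
\|f\|_Q\le C\|f\|_K^{1-\theta}\|f\|_\Ee^\theta,\qquad Q\subset Ct^{-\theta}(K+t\Ee)\quad(t>0),\label{int1}\\
\ell_Q(u)\le C\sup\{\tr(w^*u):\ \ell_{Q^\circ}(w)\le1\}\quad\text{for all }u .\label{int2}
\end{gather}
\end{lemma}

\begin{proof}
Take the unit ball of the real interpolation space between $\|\cdot\|_K$ and $\|\cdot\|_\Ee$ with parameters $\theta$ and $p$, where $1/p=1-\theta/2$. The relations \eqref{int1} are standard \cite[Section 3.5]{BL}. The two given spaces have types $1$ and $2$ with constant $1$, so this space has type $p>1$ with a constant depending only on $\theta$ \cite[Section 7.1]{HNVW}. By Pisier's theorem \cite{P1}, its $K$-convexity constant is bounded in terms of $\theta$. Inequality \eqref{int2} is the trace-duality form of $K$-convexity \cite[Chapter 3]{P2}.
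\end{proof}

\section{Approximation by sets of small pseudo-dimension}\label{Upper}

In this section we construct the sets which give the upper bound in Theorem \ref{ThBall}. All constants here are absolute, and $\{t\}$ is the fractional part of $t$. We need one auxiliary lemma.

\begin{lemma}\label{Noise}
Let $N$ be sufficiently large, $T\ge N$, $k:=\lceil100T/\log N\rceil$, and let $Y$ be a set with $|Y|\le e^T$. Let $\xi$ be uniformly distributed in $\sqrt kB^{2k}$. There are unit vectors $v_x\in\RR^{2k}$, $x\in Y$, such that for any distinct $x_1,\dots,x_k\in Y$ and any intervals $I_1,\dots,I_k$ of length $\lambda$,
\[
\PP\bigl(\{\ip\xi{v_{x_i}}\}\in I_i,\ i=1,\dots,k\bigr)\le(CN^{1/20}\lambda)^k .
\]
\end{lemma}

\begin{proof}
Choose the $v_x$ independently and uniformly on the sphere. The distance $\Delta$ of such a vector from a fixed subspace of dimension at most $k$ satisfies $\PP(\Delta\le t)\le(Ct)^k$, and hence $\EE\Delta^{-k/2}\le C^k$. The $k$-volume spanned by $v_{x_1},\dots,v_{x_k}$ is a product of $k$ successive distances of this kind. By Markov's inequality, it is less than $N^{-k/20}$ with probability at most $C^{k^2}N^{-k^2/40}<e^{-Tk}$. We can therefore fix the vectors so that all these volumes are at least $N^{-k/20}$.

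The orthogonal projection of $\xi$ onto a $k$-dimensional subspace has density at most $k^{-k/2}\vol B^k/\vol B^{2k}\le C^k$. So $(\ip\xi{v_{x_i}})_{i=1}^k$ has density at most $(CN^{1/20})^k$. By Lemma \ref{Sudakov}, its support is covered by $C^k$ balls of radius $\sqrt k$, and hence meets at most $C^k$ unit lattice cubes. Reduction modulo $\ZZ^k$ thus multiplies the bound for the density by at most $C^k$.
\end{proof}

\begin{theorem}\label{ThUpper}
For $N\ge1$ and $0<\delta\le1$ we have $\kappa(N,\delta)\le CN\log(2/\delta)/\log(2N/\delta)$.
\end{theorem}

\begin{proof}
Since $\kappa(N,\delta)\le N$, it suffices to show that $\kappa(N,3\delta)\le CT/\log N$ for large $N$ and $N^{-1/8}\le\delta\le1$, where $T:=N\log(3/\delta)$. Let $Y\subset B^N$ be a $\delta$-net with $|Y|\le e^T$. Take $k$ and $v_x$ from Lemma \ref{Noise}, and independent copies $\xi_y$, $y\in Y$, of $\xi$. Define
\[
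g_y(x):=\ip yx+\delta\{\ip{\xi_y}{v_x}\},\qquad x,y\in Y .
\]
Rounding $x$ and $y$ to the net gives an approximation on $B^N\times B^N$ with error at most $3\delta$. Put $n:=C_1k$, where $C_1\ge100$ is an integer to be chosen, and $\eta:=N^{-1/3}$. We will show that, for a suitable choice of the $\xi_y$, the functions $g_y$ shatter no $n$ points of $Y$.

Consider distinct points $x_1,\dots,x_n\in Y$ and levels $t_i\in\eta\ZZ\cap[-2,3]$. Call $y$ {\em bad} for these data if $|g_y(x_i)-t_i|\le11\eta$ for at least $k$ indices $i$. By Lemma \ref{Noise}, for large $N$ this has probability at most
\[
2^n\bigl(CN^{1/20}\eta/\delta\bigr)^k\le N^{-k/10}\le e^{-10T}.
\]
These events are independent for different $y$. Hence there are $n$ bad points $y$ with probability at most $e^{-9Tn}$. The data can be chosen in at most $e^{2Tn}$ ways. So we can fix the $\xi_y$ in such a way that every choice of data has fewer than $n$ bad points.

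Now take distinct $x_1,\dots,x_n$ and arbitrary levels $t_i$. We may assume that $t_i\in[-1,2]$, since all values of the $g_y$ lie there. By rounding the levels we see that, apart from fewer than $n$ points $y$,
\begin{equation}\label{far}
|g_y(x_i)-t_i|>10\eta\quad\text{for all but at most $k$ indices }i .
\end{equation}
Apply Lemma \ref{Sudakov} to the vectors $(\ip y{x_i})_i$ with radius $\eta\sqrt n$, and to the vectors $(\ip{\xi_y}{v_{x_i}})_i$ with radius $\sqrt n/100$. As $N^{2/3}\le k$, we obtain at most $C^k$ pairs of centres $(z,z')$. For each $y$ one of these pairs satisfies
\begin{equation}\label{near}
|\ip y{x_i}-z_i|\le10\eta,\qquad|\ip{\xi_y}{v_{x_i}}-z_i'|\le1/10
\end{equation}
for all but at most $n/50$ indices. If both \eqref{far} and \eqref{near} hold at $i$, then
\[
{\bf 1}[g_y(x_i)>t_i]={\bf 1}\bigl[z_i+\delta\{\ip{\xi_y}{v_{x_i}}\}>t_i\bigr].
\]
On the interval $|u-z_i'|\le1/10$, the function ${\bf 1}[z_i+\delta\{u\}>t_i]$ is determined by the position of $u$ relative to two fixed numbers. Moreover, $2n$ affine functions on $\RR^{2k}$ have at most $(Cn/k)^{2k}$ sign vectors. Thus the pattern of $g_y$ differs in at most $0.03n$ places from one of $(CC_1)^{2k}$ fixed patterns. A Hamming ball of radius $0.03n$ has at most $2^{n/5}$ elements. The total number of patterns is therefore at most
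\[
n+(CC_1)^{2k}2^{n/5},
\]
which is less than $2^n$ if $C_1$ is a large enough absolute constant.
\end{proof}

\section{Lower bounds of $\rho_n(W)_\infty$}\label{LowerInf}

Both lower bounds in this section rest on the following lemma. Put
\[
\omega_N:=\frac N{2\pi e}\Bigl(\frac{\vol B^N}2\Bigr)^{2/N}.
\]
By Stirling's formula, $\omega_N\to1$ as $N\to\infty$.

\begin{lemma}\label{Key}
Let $0<\delta<\lambda$. Suppose that
\[
|\ip yz-R(y,z)-H(y,z)|\le\delta,\qquad y,z\in B^N,
\]
where $R$ has rank $r<N$ and $H$ is $(J,\eta)$-simple. Then there is $\tau\in[1-\delta/\lambda,1]$ such that
\begin{equation}\label{key}
\omega_N\,\tau\,J^{-1/N}\ \le\ (N/r)^{r/N}(\lambda\tau+N\eta)^{1-r/N},
\end{equation}
where $(N/r)^{r/N}:=1$ if $r=0$. In particular, there is an absolute constant $0<c_0<1$ such that the assumptions cannot hold with
\begin{equation}\label{impossible}
\delta=1/2,\qquad N\ge1/c_0,\qquad r\le c_0N,\qquad\log J\le c_0N,\qquad\eta\le c_0/N .
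\end{equation}
\end{lemma}

\begin{proof}
Put $E(y,z):=\ip yz-R(y,z)-H(y,z)$ and $Y:=B^N\cap h\ZZ^N$, where $h>0$ will be chosen small. We may assume that the mean of $E$ over $Y\times Y$ is non-negative, because $-E(-y,z)$ is a kernel of the same form. For a probability measure $\nu$ on $Y$, let
\[
D(\nu):=\sum_{y\in Y}\nu(y)\log\bigl(|Y|\nu(y)\bigr)\ \ge\ 0 .
\]
Choose a pair $(\nu,\mu)$ of such measures which maximizes
\[
\EE_{\nu\times\mu}E-\lambda\bigl(1-e^{-(D(\nu)+D(\mu))/N}\bigr),
\]
and put $\tau:=e^{-(D(\nu)+D(\mu))/N}$. The maximum is non-negative and $E\le\delta$, so $\tau\ge1-\delta/\lambda$. The penalty is a concave function of $D(\nu)+D(\mu)$, and hence lies below its tangent. Therefore the same pair maximizes
\[
\EE_{\nu\times\mu}E-\beta\bigl(D(\nu)+D(\mu)\bigr)
\]
with the fixed coefficient $\beta:=\lambda\tau/N$.

Let $\xi,\zeta$ be independent with distributions $\nu,\mu$. Let $a(\xi)$ and $b(\zeta)$ have mean $0$ and variance $1$. For small $|t|$, the measures $(1+ta)\nu$ and $(1\pm tb)\mu$ are probability measures. Along each of these two curves, the second derivative of $D$ at $t=0$ equals $1$. By maximality,
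\begin{equation}\label{second}
|\EE\,E(\xi,\zeta)a(\xi)b(\zeta)|\le\beta .
\end{equation}

Split $Y$ into at most $J$ classes according to the simplicity of $H$ for the measure $\mu$. Let $\pi(y)$ be a fixed representative of the class of $y$. Put
\[
\xi':=\xi-\EE(\xi\mid\pi(\xi)),\qquad\zeta':=\zeta-\EE\zeta,
\]
and denote their covariance matrices by $\Sigma_1,\Sigma_2$. Both have trace at most $1$.

We estimate the determinants from below. Let $U$ be independent of $\xi$ and uniform on $[-h/2,h/2]^N$. Conditioning does not increase differential entropy. So the differential entropy of $\xi'+U$ is at least that of $\xi+U$ given $\pi(\xi)$, which is at least $\log(h^N|Y|)-D(\nu)-\log J$. Since the Gaussian law has the largest entropy for a given covariance,
\[
\det(\Sigma_1+h^2I/12)^{1/2}\ge(2\pi e)^{-N/2}h^N|Y|\,e^{-D(\nu)}J^{-1}.
\]
The same holds for $\Sigma_2$ and $\mu$, without the factor $J^{-1}$. As $h\to0$, we have $h^N|Y|\to\vol B^N$, and $\det(\Sigma+h^2I/12)-\det\Sigma\to0$ uniformly over covariance matrices of trace at most $1$. Also $e^{-D(\nu)}$ and $e^{-D(\mu)}$ are at least $(1-\delta/\lambda)^N$, whatever $h$ is. Hence, for small enough $h$,
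\begin{equation}\label{det}
(\det\Sigma_1\det\Sigma_2)^{1/(2N)}\ge\omega_N\tau J^{-1/N}/N .
\end{equation}

For unit vectors $u,v$, apply \eqref{second} with $a=\ip{\Sigma_1^{-1/2}u}{\xi'}$ and $b=\ip{\Sigma_2^{-1/2}v}{\zeta'}$. We have
\[
\EE\ip\xi\zeta ab=\ip{\Sigma_1^{1/2}u}{\Sigma_2^{1/2}v}.
\]
Since $\EE(a\mid\pi(\xi))=0$, we also have
\[
|\EE H(\xi,\zeta)ab|=\bigl|\EE\bigl(H(\xi,\zeta)-H(\pi(\xi),\zeta)\bigr)ab\bigr|\le\eta .
\]
Finally, $\EE R(\xi,\zeta)ab$ is a bilinear form in $(u,v)$ of rank at most $r$. It follows that all singular values of $\Sigma_2^{1/2}\Sigma_1^{1/2}$, except the $r$ largest, are at most $\beta+\eta$. The sum of all of them is at most $(\tr\Sigma_1\tr\Sigma_2)^{1/2}\le1$, so the product of the $r$ largest is at most $r^{-r}$. Thus
\[
(\det\Sigma_1\det\Sigma_2)^{1/2}\le r^{-r}(\beta+\eta)^{N-r}.
\]
Together with \eqref{det}, this gives \eqref{key}.

For the last assertion take $\lambda=3/4$, so that $\tau\in[1/3,1]$. Under \eqref{impossible}, as $c_0\to0$ the two sides of \eqref{key} tend uniformly to $\tau$ and $3\tau/4$. This is a contradiction.
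\end{proof}

\begin{theorem}\label{ThLowerBall}
For $N\ge1$ and $0<\delta\le\delta_0<1$ we have $\kappa(N,\delta)\ge cN\log(2/\delta)/\log(2N/\delta)$, where $c$ depends only on $\delta_0$.
\end{theorem}

\begin{proof}
Since $\delta<1$, one function does not suffice, and $n:=\kappa(N,\delta)\ge1$. So we may assume that $N$ is so large that $\omega_N\ge\delta_0^{1/8}$. Truncate the approximants $g_y$ to $[-1,1]$. By Lemma \ref{Haussler}, the kernel $H(y,z):=g_y(z)$ is $(J,\eta)$-simple with $J=(22/\eta)^{2n}$. Apply Lemma \ref{Key} with
\[
R=0,\qquad\lambda=\delta^{1/2},\qquad N\eta=(1-\delta^{1/2})(\delta^{1/4}-\delta^{1/2}).
\]
Dividing \eqref{key} by $\tau\ge1-\delta^{1/2}$, we get $\omega_NJ^{-1/N}\le\delta^{1/4}$. Hence $\delta^{-N/8}\le J\le(CN/\delta)^{2n}$, which proves the theorem.
\end{proof}

We turn to general convex sets. The next lemma produces a Euclidean structure adapted to two given bodies. By $\sigma_i(\cdot)$ we denote the singular values in non-increasing order.

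\begin{lemma}\label{Position}
Let $\dim V_1=l$ and $V_2=V_1^*$, and let the bodies $Q_j\subset V_j$ satisfy \eqref{int2} with a constant $C_0$. Let $1<a\le b$, $m\ge1$ and $A>0$. Suppose that
\begin{equation}\label{singular}
\sigma_i(u_2^*u_1)\le Ai^{-1}\psi_{a,b}(i/m),\qquad i=1,\dots,l,
\end{equation}
for all $u_j:\RR^l\to V_j$ with $\ell_{Q_j}(u_j)\le1$. Then there are mutually polar ellipsoids $\Ee_j\subset V_j$ such that
\[
c_s(Q_j,\Ee_j)\le CA^{1/2}\psi_{0,b/2+1}(s/m),\qquad s>0,\quad j=1,2,
\]
where $C$ depends only on $a,b,C_0$.
\end{lemma}

\begin{proof}
By rescaling the bodies we may take $A=1$. Fix $p>1/(a-1)$. For isomorphisms $S_j:V_j\to\RR^l$ put $\Delta:=(S_1S_2^*)^{-1}$, so that $\ip f\phi=\ip{\Delta S_1f}{S_2\phi}$ on $V_1\times V_2$. Choose $S_1,S_2$ to minimize
\[
\ell_{Q_1^\circ}(S_1^*)^2+\ell_{Q_2^\circ}(S_2^*)^2+\frac2p\sum_i\log\bigl(1+\sigma_i(\Delta)^p\bigr).
\]
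The minimum exists, because $S_1$, $S_2$ and $(S_1S_2^*)^{-1}$ are bounded on sublevel sets. By orthogonal invariance we may assume that $\Delta=\operatorname{diag}(\sigma_i)$ with $\sigma_1\ge\dots\ge\sigma_l>0$. Put
\[
t_i:=\frac{\sigma_i^p}{1+\sigma_i^p},\qquad T:=\operatorname{diag}(t_i),\qquad\mu:=\tr T .
\]

If one of the $S_j$ is replaced by $(I+tU)S_j$, the last term of the functional changes by $-2t\tr(UT)+O(t^2)$. For $U=\pm I$, minimality gives $\ell_{Q_j^\circ}(S_j^*)^2=\mu$. For arbitrary $U$, minimality and the triangle inequality then give
\[
\tr(UT)\le\mu^{1/2}\ell_{Q_j^\circ}(S_j^*U^*).
\]
By \eqref{int2} with $w=S_j^*U^*$, the maps $u_j:=S_j^{-1}T$ satisfy $\ell_{Q_j}(u_j)\le C_0\mu^{1/2}$. Since $u_2^*u_1=T\Delta T$, assumption \eqref{singular} yields
\begin{equation}\label{ti}
t_i^2\sigma_i\le C_0^2\,\mu\,i^{-1}\psi_{a,b}(i/m).
\end{equation}
The left side is at least $t_i^\gamma$, where $\gamma:=2+1/p<1+a$. Therefore
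\[
\mu\le m+\sum_{i>m}\bigl(C_0^2\mu m^ai^{-1-a}\bigr)^{1/\gamma}\le m+Cm(\mu/m)^{1/\gamma},
\]
and so $\mu\le Cm$. If $\sigma_i\ge1$, then $t_i\ge1/2$. Hence \eqref{ti} gives $\sigma_i\le C\psi_{0,b+1}(i/m)$ for all $i$.

The ellipsoids $\Ee_j:=\{f:|\Delta^{1/2}S_jf|\le1\}$ are mutually polar. By \eqref{PTJ}, we have $|S_jf|\le C(m/s)^{1/2}\|f\|_{Q_j}$ on a subspace of codimension at most $s$. Requiring in addition that the first $\lfloor s\rfloor$ coordinates of $S_jf$ vanish, we obtain
\[
c_{2s}(Q_j,\Ee_j)\le C(m/s)^{1/2}\psi_{0,b+1}(s/m)^{1/2}\le C\psi_{0,b/2+1}(2s/m).\qedhere
\]
\end{proof}

\begin{theorem}\label{ThLowerInf}
Let $W$ be a bounded convex subset of $L_\infty$, and put
\[
\chi_s:=\min\bigl\{\varepsilon_s(W)_\infty,\ \rho_{s/\log(s+2)}(W)_\infty\bigr\}.
\]
For $1<a\le b$ and $m\ge1$ we have, with $C$ depending only on $a$ and $b$,
\[
\varepsilon_m(W)_\infty\ \le\ C\sup_{s>0}\frac{\chi_s}{\psi_{a,b}(s/m)} .
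\]
\end{theorem}

\begin{proof}
Write $\psi=\psi_{a,b}$. By homogeneity, it is enough to show that $\chi_s\le\psi(s/m)$ for all $s>0$ implies $\varepsilon_m(W)_\infty\le C$. If $\varepsilon_m(W)_\infty>t$, then $W$ has $2^{\lfloor m\rfloor}+1$ elements whose mutual distances exceed $t$, and these distances already exceed $t$ on a finite part of $\Omega$. Passing to the convex hull of their restrictions, we may assume that $\Omega$ is finite and that $W$ is a polytope with more than one point. After a translation, $0\in W$. Since $\chi_s=\varepsilon_0(W)_\infty$ for $s<1$, the diameter of $W$ is at most $R_0:=2\psi(1/m)$.

Let $K_1:=W-W$ and $V_1:=\operatorname{span}K_1$. Let $K_2$ be the unit ball of $V_2:=V_1^*$ for the norm dual to $\|\cdot\|_\infty$.

\smallskip
{\em Step 1: approximating kernels.} Let $s\ge1$, $\Lambda\ge2$ and $\delta_s:=\psi(s/m)$. We construct a kernel $H_s$ on $K_1\times K_2$ such that
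\begin{equation}\label{Hs}
|\ip f\phi-H_s(f,\phi)|\le4\delta_s,\qquad H_s\ \text{is}\ \Bigl(\Lambda^{Cs},\frac{c_0\delta_s}{\Lambda s}\Bigr)\text{-simple},
\end{equation}
with $C$ independent of $\Lambda$.

Take $G$ with $E(W,G)_\infty<2\delta_s$ and with either $|G|\le2^s$ or $\dimp G\le s/\log(s+2)$. Truncate its elements to $[-R_0,R_0]$. Write each $f\in K_1$ as $f'-f''$ with $f',f''\in W$, and put $g_f:=g'-g''$, where $g',g''\in G$ are within $2\delta_s$ of $f',f''$. Extend each $\phi\in K_2$ to a signed measure $\tilde\phi$ on $\Omega$ of norm at most $1$. Then $H_s(f,\phi):=\int g_f\,d\tilde\phi$ has the first property in \eqref{Hs}.

For a finitely supported probability measure $\mu$ on $K_2$ and any function $g$ on $\Omega$,
\[
\int\Bigl(\int g\,d\tilde\phi\Bigr)^2d\mu(\phi)\le\int g^2\,d\bar\mu,\qquad\bar\mu:=\int|\tilde\phi|\,d\mu(\phi),
\]
and $\bar\mu$ has mass at most $1$. Put $\eta:=c_0\delta_s/(\Lambda s)$. Since $R_0\le2s^b\delta_s$, Lemma \ref{Haussler} splits $G$ into at most
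\[
\max\bigl\{2^s,\ (C\Lambda s^{b+1})^{2s/\log(s+2)}\bigr\}\le\Lambda^{Cs}
\]
classes of diameter at most $\eta/2$ in $L_2(\bar\mu)$. Classifying $f$ by the classes of $g'$ and $g''$ gives the second property in \eqref{Hs}.

We now fix $\Lambda\ge4/c_0$ so large that the number $\Lambda^{Cs}$ in \eqref{Hs} is at most $e^{c_0\Lambda s}$.

\smallskip
{\em Step 2: interpolation with an ellipsoid.} Fix $\theta>0$ with $a':=(1-2\theta)a>1$, and put
\[
\Gamma:=\frac b2+\frac1{1-2\theta},\qquad b':=(1-2\theta)b+2\theta\Gamma .
\]
Let $M$ be the infimum, over all mutually polar ellipsoids $\Ee_j\subset V_j$, of
\begin{equation}\label{M}
\max_{j=1,2}\ \sup_{s>0}\frac{c_s(K_j,\Ee_j)}{\psi_{0,\Gamma}(s/m)} .
\end{equation}
It is finite. By \eqref{Carl},
\[
\varepsilon_m(W)_\infty\le\inf_{\Ee_1}\varepsilon_{m/2}(K_1,\Ee_1)\,\varepsilon_{m/2}(\Ee_1,K_2^\circ)\le CM^2 .
\]
It remains to show that $M\le C$, and we may assume that $M\ge1$. Choose $\Ee_1,\Ee_2$ with
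\[
c_s(K_j,\Ee_j)\le h_s:=2M\psi_{0,\Gamma}(s/m),\qquad s>0 .
\]
Notice that $h_s^2\ge\delta_s$. Let $Q_j$ be the body which Lemma \ref{Interp} associates with $K_j$ and $\Ee_j$. We claim that, whenever $\ell_{Q_j}(u_j)\le1$,
\begin{equation}\label{claim}
\sigma_N(u_2^*u_1)\le CM^{2\theta}N^{-1}\psi_{a',b'}(N/m),\qquad1\le N\le\dim V_1 .
\end{equation}

Denote the left side by $\sigma$. Restricting $u_1,u_2$ to their first $N$ singular directions and composing with diagonal contractions, we get maps $\tilde u_j:\RR^N\to V_j$ with $\ip{\tilde u_1y}{\tilde u_2z}=\sigma\ip yz$. Suppose first that $N\ge\Lambda$, and put $s:=N/\Lambda$ and $t:=\delta_s/h_s$. By \eqref{PTJ} and \eqref{int1}, there are subspaces $F_j$ of dimension at most $s$ such that, for $y,z\in B^N$,
\[
\tilde u_1y\in F_1+\gamma(f_y+te_y),\qquad\tilde u_2z\in F_2+\gamma(\phi_z+te_z'),
\]
where $\gamma:=Cs^{-1/2}t^{-\theta}$, $f_y\in K_1$, $e_y\in\Ee_1$, $\phi_z\in K_2$ and $e'_z\in\Ee_2$. Hence $\sigma\ip yz$ is the sum of a kernel of rank at most $2s$ and of
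\begin{equation}\label{four}
\gamma^2\bigl(\ip{f_y}{\phi_z}+t\ip{f_y}{e'_z}+t\ip{e_y}{\phi_z}+t^2\ip{e_y}{e_z'}\bigr).
\end{equation}
By the dual form of $c_s(K_j,\Ee_j)\le h_s$, each of the kernels $\ip{f_y}{e'_z}$ and $\ip{e_y}{\phi_z}$ is uniformly within $h_s$ of a kernel of rank at most $s$. Using \eqref{Hs}, we find a kernel $R$ of rank at most $4s\le c_0N$ with
\[
|\sigma\ip yz-R(y,z)-\gamma^2H_s(f_y,\phi_z)|\le\gamma^2(4\delta_s+2th_s+t^2)\le7\gamma^2\delta_s .
\]
If $\sigma>14\gamma^2\delta_s$, then division by $\sigma$ puts us in the situation \eqref{impossible}, which Lemma \ref{Key} excludes. Therefore
\begin{equation}\label{sigma}
\sigma\le14\gamma^2\delta_s=Cs^{-1}\delta_s^{1-2\theta}h_s^{2\theta}=CM^{2\theta}s^{-1}\psi_{a',b'}(s/m).
\end{equation}
If $N<\Lambda$, use the same decomposition with $s=1/2$. Then all the finite-rank parts vanish, and $|\ip{f_y}{\phi_z}|\le R_0\le2\delta_s$. So \eqref{sigma} follows directly from \eqref{four}. In both cases $s\asymp N$, and \eqref{claim} is proved.

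\smallskip
{\em Step 3: a better ellipsoid.} By \eqref{claim} and Lemma \ref{Position}, there are mutually polar ellipsoids $\Ee_j'$ with
\[
c_s(Q_j,\Ee_j')\le CM^\theta\psi_{0,b'/2+1}(s/m).
\]
By \eqref{int1}, $c_s(K_j,Q_j)\le Ch_s^\theta$. Our choice of $\Gamma$ gives $\theta\Gamma+b'/2+1=\Gamma$, and so
\[
c_{2s}(K_j,\Ee_j')\le CM^{2\theta}\psi_{0,\Gamma}(2s/m),\qquad s>0 .
\]
Taking $\Ee_1',\Ee_2'$ in \eqref{M}, we get $M\le CM^{2\theta}$. Since $2\theta<1$, this means that $M\le C$.
\end{proof}

\section{Lower bounds of $\rho_n(W)_q$ for $q<\infty$}\label{LowerQ}

In this section $1\le q<\infty$, $1-1/q<a\le b$ and $\psi=\psi_{a,b}$. The constants depend only on $a,b,q$. Lemma \ref{Haussler} requires a common majorant of the functions, and the following lemma provides one. The reason is that, without such a majorant, sums of elements of $W$ would have disjoint peaks and hence too much entropy.

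\begin{lemma}\label{Majorant}
Let $W\subset L_q$ be convex, $s_0\ge1$ and $t:=\varepsilon_{s_0}(W)_q>0$. Suppose that $\varepsilon_s(W)_q\le2t\psi(s/s_0)$ for all $s>0$, and put $k:=\lfloor s_0\rfloor$. Then there are a function $u\ge0$ with $\|u\|_q\le Ct$ and a subset $A'$ of a translate of $W$ such that $|A'|\ge2^{3k/10-4}$ and, for $f,f'\in A'$,
\[
\|f-f'\|_q\ge t/2\quad(f\ne f'),\qquad\|(|f|-u)_+\|_q\le t/25 .
\]
\end{lemma}

\begin{proof}
The set $W$ contains more than $2^k$ elements with mutual distances at least $t/2$. Since $\varepsilon_{k/2}(W)_q\le Ct$, at least $2^{k/2}$ of them lie in one ball of radius $Ct$. Denote this finite set by $A$. After a translation, $\|f\|_q\le Ct$ for $f\in A$.

Put $\eta:=t/100$. For an integer $r\ge20$ we have $\varepsilon_{kr/10}(rW)_q\le2rt(r/20)^{-a}$. Since $1-a<1/q$, we can fix $r$, depending only on $a$ and $q$, so that $rW$ is covered by at most $2^{kr/10}$ balls of radius $r^{1/q}\eta$. Let $\xi_1,\dots,\xi_r$ be independent and uniform in $A$. By convexity, $S:=\xi_1+\dots+\xi_r\in rW$.

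Define the functions
\[
v:=(\EE|\xi_1|^q)^{1/q},\qquad Z:=\sum_{i\ne j}|\xi_i|^q\,{\bf 1}[|\xi_j|>\Lambda v].
\]
We have $\|v\|_q\le Ct$. By independence and Markov's inequality, $\EE\|Z\|_1\le r^2\Lambda^{-q}\|v\|_q^q$. So we can fix a constant $\Lambda$ such that $\|Z\|_1\le r\eta^q$ with probability at least $1/2$. Then one of the centres $z$ of the covering satisfies
\begin{equation}\label{event}
\PP\bigl(\|S-z\|_q^q\le r\eta^q,\ \|Z\|_1\le r\eta^q\bigr)\ge2^{-kr/10-1}.
\end{equation}
This event is non-empty, so $\|z\|_q\le Ct$. Put $u:=|z|+r\Lambda v$. Then $\|u\|_q\le Ct$, and at every point
\begin{equation}\label{pointwise}
\sum_i(|\xi_i|-u)_+^q\le|S-z|^q+Z .
\end{equation}
Indeed, only indices with $|\xi_i|>\Lambda v$ contribute to the sum. If there are at least two of them, the sum is at most $Z$. If there is exactly one, then $|\xi_i|\le|S|+r\Lambda v\le|S-z|+u$.

Let $A':=\{f\in A:\|(|f|-u)_+\|_q\le4\eta\}$. Integrating \eqref{pointwise}, we see that on the event in \eqref{event} at least $r/2$ of the $\xi_i$ belong to $A'$. Hence
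\[
2^r(|A'|/|A|)^{r/2}\ge2^{-kr/10-1},
\]
and so $|A'|\ge2^{-k/5-4}|A|\ge2^{3k/10-4}$.
\end{proof}

\begin{theorem}\label{ThLowerQ}
Let $W$ be a bounded convex subset of $L_q$. For every $m\ge1$,
\[
\varepsilon_m(W)_q\ \le\ C\sup_{s>0}\frac{\rho_s(W)_q}{\psi(s/m)} .
\]
\end{theorem}

\begin{proof}
As in the proof of Theorem \ref{ThLowerInf}, we may assume that $W$ is a polytope with more than one point. Then $M:=\sup_s\varepsilon_s(W)_q/\psi(s/m)$ is positive and finite. Choose $s_0$ with
\[
t:=\varepsilon_{s_0}(W)_q\ge M\psi(s_0/m)/2 .
\]
By submultiplicativity of $\psi$, we have $\varepsilon_s(W)_q\le2t\psi(s/s_0)$ for all $s$. It suffices to prove that
\begin{equation}\label{local}
\rho_{cs_0}(W)_q\ge t/10,
\end{equation}
since then $\varepsilon_m(W)_q\le M\le20\psi(c)\,\rho_{cs_0}(W)_q/\psi(cs_0/m)$. If $cs_0<1$, then \eqref{local} follows from $\rho_0=\varepsilon_0$. So, by taking $c$ small, we may assume that $s_0$ is large.

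Take $A'$ and $u$ from Lemma \ref{Majorant}, and translate $W$ accordingly. Suppose that $\dimp G\le n$ and $E(W,G)_q<t/10$. For $f\in A'$ choose $g_f\in G$ with $\|f-g_f\|_q<t/10$. Let $T$ denote truncation to $[-u,u]$. Then
\[
\|f-Tg_f\|_q\le\|f-Tf\|_q+\|f-g_f\|_q\le t/25+t/10,
\]
so the functions $Tg_f$ have mutual distances at least $t/5$. The functions $Tg_f/u$ are bounded by $1$ and form a set of pseudo-dimension at most $n$. For the probability measure $\mu$ with density $u^q/\|u\|_q^q$ and for $f\ne f'$,
\[
\|Tg_f/u-Tg_{f'}/u\|_{L_1(\mu)}\ge2^{1-q}\bigl(t/(5\|u\|_q)\bigr)^q\ge C^{-1}.
\]
Lemma \ref{Haussler} gives $2^{3k/10-4}\le C^n$. Hence $n>cs_0$ for a small constant $c$, which proves \eqref{local}.
\end{proof}

\section{Asymptotic orders of optimal recovery}\label{Orders}

\begin{proof}[Proof of Theorem \ref{ThBall}]
The order of $\kappa(N,\delta)$ is given by Theorems \ref{ThUpper} and \ref{ThLowerBall}. The signs of approximants with error $\gamma/2$ form a disambiguation of VC-dimension at most $\kappa(N,\gamma/2)$; here we put $\sgn0:=-1$.

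Conversely, let $\{h_y\}$ be a disambiguation. For non-zero $y,x\in B^N$ put
\[
g_y(x):=\tfrac12(1-\gamma)\,h_{y/|y|}(x/|x|),
\]
and use a fixed unit vector in place of $0/|0|$. If $g_y(x)>0$, then $-\gamma<\ip yx\le1$. If $g_y(x)<0$, then $-1\le\ip yx<\gamma$. In both cases $|g_y(x)-\ip yx|\le(1+\gamma)/2<1$. So the VC-dimension is at least $\kappa(N,(1+\gamma)/2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThMain}]
For $q=\infty$ let $\chi_s$ be as in Theorem \ref{ThLowerInf}, and for $q<\infty$ put $\chi_s:=\rho_s(W)_q$. In both cases $\chi_s$ is non-increasing and $\chi_s\le\varepsilon_s(W)_q$. Choose $\eta>0$ with $a:=\alpha-2\eta>1-1/q$, and put $b:=\alpha+2\eta$. For $s>0$ and $m\ge1$,
\[
\frac{\varphi(s)}{\psi_{a,b}(s/m)}\ll\varphi(m)\min(s/m,m/s)^\eta .
\]
Hence Theorems \ref{ThLowerInf} and \ref{ThLowerQ} give
\begin{equation}\label{transfer}
\frac{\varepsilon_m(W)_q}{\varphi(m)}\ \ll\ \sup_{s>0}\ \frac{\chi_s}{\varphi(s)}\min(s/m,m/s)^\eta .
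\end{equation}
Thus $\chi_s\ll\varphi(s)$ implies $\varepsilon_m(W)_q\ll\varphi(m)$.

Suppose next that $\varepsilon_m(W)_q\asymp\varphi(m)$. Then $\chi_s/\varphi(s)$ is bounded above, and the left side of \eqref{transfer} is bounded below. So for a large constant $\Lambda$ the supremum may be restricted to $m/\Lambda\le s\le\Lambda m$. By monotonicity $\chi_{m/\Lambda}\gg\varphi(m)$, and therefore $\chi_s\asymp\varphi(s)$ for $s\ge1$.

Together with $\rho_n\le\varepsilon_n$, these two implications prove (i). They also prove (ii), because $s/\log(s+2)\asymp n$ means $s\asymp n\log n$, and $\varphi(n\log n)\asymp\varphi(n)(\log n)^{-\alpha}$.

We turn to (iii). Place the balls $\Omega_j:=2^{-\alpha j}B^{2^j}$, $j\ge1$, in mutually orthogonal subspaces of $\ell_2$, and let $\Omega$ be their union. Let $W$ consist of the functions which on each $\Omega_j$ have the form $\ip{y_j}x$ with $|y_j|\le1$. It is a compact convex symmetric subset of $C(\Omega)$. The usual volume estimates show that its covering number at radius $2^{-\alpha J}$ has logarithm of order $2^J$. Hence $\varepsilon_n(W)_\infty\asymp n^{-\alpha}$.

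To approximate $W$ with error $2^{-\alpha J}$, use Theorem \ref{ThUpper} on $\Omega_j\setminus\{0\}$ for $j\le J$, and the zero function elsewhere. The resulting set has pseudo-dimension at most
\[
\sum_{j=1}^J\kappa\bigl(2^j,2^{-\alpha(J-j)}\bigr)\ll\sum_{j=1}^J2^j\,\frac{1+J-j}J\ll\frac{2^J}J .
\]
So $\rho_n(W)_\infty\ll(n\log n)^{-\alpha}$, and (ii) gives the reverse inequality. The space $\Omega$ is a compact, connected and locally connected metric space. By the Hahn--Mazurkiewicz theorem it is a continuous image of $\II^d$. Composition with such a mapping transfers $W$ to $C(\II^d)$ without changing $\varepsilon_n$ or $\rho_n$.

For the last assertion, let $w_j$ be the indicators of disjoint sets of positive measure in $\II^d$, normalized in $L_q$. For a sequence $1\ge\lambda_j\downarrow0$ put
\[
W:=\Bigl\{\sum_jx_jw_j:\ \sum_j|x_j|/\lambda_j\le1\Bigr\}.
\]
This set is compact and convex. Retaining the $n$ largest coefficients gives an error at most $(n+1)^{-(1-1/q)}$. The $n$-term sums of the $w_j$ have pseudo-dimension at most $n$. Indeed, shattered points lie in distinct supports, and on such points the pattern of an $n$-term sum differs from that of the zero function in at most $n$ places. On the other hand, the elements $\lambda_jw_j$ show that $\varepsilon_n(W)_q\ge\lambda_{2^n+1}/2$, and this can tend to zero as slowly as we wish.
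\end{proof}

We close with some consequences. In the range of Theorem \ref{ThMain}(i), each known order of entropy numbers of a convex class gives the order of $\rho_n$, and through \eqref{sampling} that of $r_n$. For the periodic class ${\bf W}^r_1$ of functions of $d\ge2$ variables with mixed derivative bounded in $L_1$, the result of Malykhin and Temlyakov \cite{MT} yields
\[
\rho_n({\bf W}^r_1)_q\asymp n^{-r}(\log n)^{(d-1)r+1/2},\qquad1\le q<\infty,\quad r>\max(1/2,1-1/q).
\]
For the unit ball $W$ of the variation space of ${\rm ReLU}^k$ ridge functions on $B^d$, $d\ge2$, the result of Siegel and Xu \cite{SX} yields $\rho_n(W)_2\asymp n^{-1/2-(2k+1)/(2d)}$.

Finally, a ReLU network of fixed architecture with $n$ weights generates a set of pseudo-dimension $O(n^2)$, whatever its depth \cite{BHLM}. Let $W$ be any convex class on $\II^d$ with $\varepsilon_n(W)_q\asymp n^{-\alpha}$ and $\alpha>1-1/q$. By Theorem \ref{ThMain}, the error of approximation of $W$ by such a network is at least $cn^{-2\alpha}$ for $q<\infty$, and at least $c(n^2\log n)^{-\alpha}$ for $q=\infty$.

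\end{document}
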